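# Microscopic derivation of collective modes and correlations in trapped one-component plasmas

Claude

*Autonomous unpublished manuscript*

The time-dependent equilibrium correlations of a trapped one-component plasma are derived from Newton's equations for point charges. The plasma may have any smooth shape, any uniform magnetic field and any coupling. It need only be large compared with the Debye length and the interparticle distance. The time-dependent part of the charge correlations is proved to converge to the sum over collective modes. The static part also converges, with Gaussian fluctuations, once a vanishingly small random imperfection is added to the trap; without it, this can fail. The correlations of a magnetized spheroid are computed explicitly.

PACS numbers: 05.20.-y, 52.25.Gj, 52.27.Jt, 52.35.Fp

## I. INTRODUCTION

On large scales, the fluctuations of a classical plasma are expected to be those of a conductor, whatever its microscopic structure [1,2]. Téllez [3] used this principle to compute the static correlations of a spheroidal one-component plasma. By giving the energy $k_BT$ to each collective mode, he also obtained the time-dependent correlations of an unmagnetized sphere, a magnetized half space and a magnetized disk. He did not treat the dynamics of the magnetized spheroid, which is the case of a Penning trap. Its modes are known [4] and have been simulated [5], and thermally excited modes have been observed in electron plasmas [6].

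These calculations assume the macroscopic description. Derivations of the related sum rules assume linear screening or a decay of correlations [1,7]. The rigorous results that we know of are the following.

- In two dimensions, the static fluctuations are Gaussian at any coupling [8,9].
- In three dimensions, the static central limit theorem is conditional on the absence of a phase transition and on a free-energy estimate which is not yet available [10]. At fixed coupling, smooth sums over $N$ particles are known to fluctuate by at most $N^{1/3}$ [10,11], whereas the macroscopic theory predicts $N^{1/6}$.
- For the dynamics, linearized or fluctuation limits have been proved or announced in the mean-field regime, where the Debye length is comparable to the size of the system [12]. The cold-fluid limit of Ref. [13] is a law of large numbers and does not resolve thermal fluctuations.

In this paper the macroscopic description is proved, in every dimension $d\ge2$, with no assumption on the phase and no cutoff in the Coulomb force. Section II gives the exact static variance, of order $N^{1/3}$ in three dimensions at fixed coupling, and the central limit theorem, for a trap with a generic small imperfection (Theorem 1). Section III shows that in every trap the time-dependent part of the correlations is given by the collective modes (Theorem 2). It ends with the magnetized spheroid.

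Several tools are borrowed: isotropic averaging [14], the transport identity [8,10] and its use in Stein's method [15], a variance inequality of Mermin's type [16], and generic perturbations as used for spin glasses [17]. Following the motion through frequency moments is familiar from approximate theories of strongly coupled plasmas [18]. The new point is that the equations for the current and for the *force* close in mean square. The singular pair term in the equation for the charge then never has to be estimated.

## II. STATIC CORRELATIONS IN A TRAPPED PLASMA

### A. The model

Let $g$ be the Coulomb potential in $\mathbb R^d$, with $-\Delta g=\delta$. The $N$ particles obey

$$\dot x_i=v_i,\qquad \dot v_i=-\nabla_iU+Bv_i,\qquad U=\sum_iV_N(x_i)+\frac1N\sum_{i<j}g(x_i-x_j),\tag{2.1}$$

where the constant antisymmetric matrix $B$ represents the magnetic field. A Penning trap has this form in the rotating frame. The initial state has the Gibbs weight $\exp[-\beta(U+\sum|v_i|^2/2)]$. Averages are written $\langle Y\rangle$, and $\|Y\|=\langle |Y|^2\rangle^{1/2}$.

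For a uniform plasma of unit volume, the time unit is $\omega_p^{-1}$ and the Debye length is $\lambda=\beta^{-1/2}$. We take the limit

$$N\to\infty,\qquad \beta=\beta_N\to\infty,\tag{2.2}$$

with no relation between the two. Fixed coupling corresponds to $\beta\propto N^{2/d}$.

The trap is $V_N=V+W_N$, where $\|W_N\|_{C^2}\to0$; the choice $W_N=0$ is allowed. We assume that $V$ is $C^2$, has bounded second derivatives, and grows quadratically. We also assume that there are a bounded connected domain $\Sigma$ with smooth boundary and a bounded probability density $n$, positive in $\Sigma$ and zero outside, such that

$$\zeta=V+g*n\quad\text{vanishes on }\bar\Sigma\text{ and is positive elsewhere.}\tag{2.3}$$

For a harmonic trap, $\Sigma$ is an ellipsoid and $n$ is constant. Energy conservation excludes collisions and escape, so the flow exists for all times. It preserves the Gibbs measure.

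Let $\mu_N=N^{-1}\sum\delta_{x_i}$. Test functions $f,h$ are $C^2$, and bounded together with their first two derivatives. For such an $f$ and a bounded continuous vector field $u$, define

$$\rho(f)=\sqrt{\beta/N}\sum_i\big[f(x_i)-\langle f(x_i)\rangle\big],\qquad J(u)=\sqrt{\beta/N}\sum_iu(x_i)\cdot v_i .\tag{2.4}$$

With a subscript denoting time, the object of study is

$$C^N_{fh}(t)=\langle\rho_t(f)\rho_0(h)\rangle .\tag{2.5}$$

The macroscopic quantities are defined as follows. Let $P=\nabla\Delta^{-1}\mathrm{div}$ be the orthogonal projection on gradients in $L^2(\mathbb R^d;\mathbb R^d)$. Put $Su=P(nu)$ for $u\in L^2(n\,dx;\mathbb R^d)$, and let $\mathcal G$ be the closure of the range of $S$. A gradient is orthogonal to $\mathcal G$ exactly when it vanishes in $\Sigma$. Hence $\mathcal G$ contains a unique field $e_f$ equal to $\nabla f$ in $\Sigma$, namely the gradient of least norm with that property.

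Outside $\Sigma$, $e_f$ is the field of an insulated conductor of zero total charge. Thus $\int e_f\cdot e_h$ is the static correlation predicted in Refs. [2,3]. Pairs made of a velocity field and an electric field form the Hilbert space

$$\mathcal H=L^2(n\,dx;\mathbb R^d)\oplus\mathcal G ,$$

and we set $\psi_f=(0,-e_f)$. Below, $K$ denotes constants independent of $N$ and $\beta$.

### B. Short distances

Put $r_j=|x_j-x_1|$ and

$$\nu_r=\frac1N\sum_{j\ge2}1_{r_j<r},\qquad T_\delta=\frac1N\sum_{j\ge2}r_j^{1-d}\,1_{r_j<\delta}.$$

We shall show that

$$\|T_\delta\|\le K\delta\qquad\text{for all }\delta\ge\lambda .\tag{2.6}$$

Only an upper bound $\Delta V_N\le M$ is used.

1) *Distances above $\lambda$.* Translating $x_1$ by $y$ does not change the partition function, so

$$\langle e^{-\beta[U(x_1+y,x_2,\dots)-U]}\rangle=1 .$$

By Newton's theorem, the mean of the bracket over the sphere $|y|=r$ is at most $Mr^2/2d-\Theta_r$, where $\Theta_r=N^{-1}\sum_{j\ge2}[g(r_j)-g(r)]_+$. Jensen's inequality gives $\langle e^{\beta\Theta_r}\rangle\le e^{\beta Mr^2/2d}$.

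For $r\ge\lambda$, Hölder's inequality then gives $\langle e^{\Theta_r/r^2}\rangle\le e^{M/2d}$, so that $\|\Theta_r\|\le Kr^2$. Since $\nu_r\le Kr^{d-2}\Theta_{2r}$,

$$\|\nu_r\|\le Kr^d\qquad(r\ge\lambda).\tag{2.7}$$

A sum over dyadic shells yields $\|T_\delta-T_\lambda\|\le K\delta$.

2) *Distances below $\lambda$.* Fix all the particles except $x_j$. Its conditional density is proportional to $e^{-\beta g(r_j)/N-\beta\Phi}$, with $\Delta\Phi\le M$. The function $\exp(-\beta\Phi+\beta Mr_j^2/2d)$ is subharmonic, so its means over spheres centered at $x_1$ increase with the radius. Comparing a radius $r\le\lambda$ with the radii in $[\lambda,2\lambda]$ bounds the spherical mean of the density:

$$\bar p(r)\le K\lambda^{-d}\,\pi_j\,e^{-\beta[g(r)-g(\lambda)]/N}.\tag{2.8}$$

Here $\pi_j$ is the conditional probability that $r_j<2\lambda$.

The conditional mean of $r_j^{1-d}1_{r_j<\lambda}$ is therefore at most $K\lambda^{1-d}\pi_j$. Since $r^{1-d}$ is proportional to $-g'(r)$, the conditional mean of its square is at most

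$$K\lambda^{-d}\pi_j\int_0^\lambda r^{1-d}e^{-\beta[g(r)-g(\lambda)]/N}dr=K\lambda^{-d}\pi_j\,N/\beta .$$

Expand $T_\lambda^2$. Apply the first bound twice to each off-diagonal term, and the second to each diagonal term. With (2.7),

$$\langle T_\lambda^2\rangle\le K\lambda^{2-2d}\langle\nu_{2\lambda}^2\rangle+K\beta^{-1}\lambda^{-d}\langle\nu_{2\lambda}\rangle\le K\lambda^2 .$$

This proves (2.6).

### C. Free energy

In this subsection $\langle\cdot\rangle_V$ refers to the unperturbed trap, and $U$ is its potential energy. The estimates are of a standard kind [10]. Define

$$\epsilon^2=\beta^{-1}+N^{-2/d}\quad(d\ge3),\qquad \epsilon^2=\beta^{-1}+N^{-1}\ln N\quad(d=2).$$

Let $I(\nu)=\iint g\,d\nu\,d\nu$ and $\mathcal F=U/N+I(n)/2$. Smear each particle over a sphere of radius $N^{-1/d}$, which gives a measure $\tilde\mu$. Smearing lowers the pair interactions. The self-energies and the change in the interaction with $n$ are $O(\epsilon^2)$. Hence, by (2.3),

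$$\mathcal F\ge\mu_N(\zeta)+\tfrac12I(\tilde\mu-n)-K\epsilon^2 .\tag{2.9}$$

The mean of $\mathcal F$ under $n^{\otimes N}$ is $-I(n)/2N$. Jensen's inequality therefore gives

$$\int e^{-N\beta\mathcal F}dx_1\cdots dx_N\ge e^{\beta I(n)/2-N\int n\ln n}\ge e^{-KN\beta\epsilon^2}.\tag{2.10}$$

Given $f$ and $\eta>0$, there is a $\phi\in C^2_c$ such that $f-\phi$ is constant near $\bar\Sigma$ and $\|\nabla\phi\|_2^2\le\|e_f\|_2^2+\eta$. Indeed, cut off $f$ far from $\Sigma$. Then $\nabla f-e_f$ is the gradient of a function which is constant on $\Sigma$. Because the boundary is smooth, it is an $L^2$ limit of gradients of $C_c^\infty$ functions which are constant near $\bar\Sigma$.

By (2.3), $|f-\phi-\text{const}|\le K\zeta$ everywhere. Also,

$$|(\mu_N-n)(\phi)|\le\|\nabla\phi\|_2\,I(\tilde\mu-n)^{1/2}+K\epsilon^2 .$$

With (2.9), for $|\tau|\le\tau_0(f,\eta)$,

$$\tau(\mu_N-n)(f)-\mathcal F\le\tfrac12\tau^2\|\nabla\phi\|_2^2-\tfrac12\mu_N(\zeta)+K\epsilon^2 .$$

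Multiply by $N\beta$, exponentiate and integrate. Using (2.10) and $\int e^{-\beta\zeta/2}\le K$, we find

$$\Lambda_N(\tau f):=\frac1{N\beta}\ln\big\langle e^{N\beta\tau(\mu_N-n)(f)}\big\rangle_V\le\frac{\tau^2}2\big(\|e_f\|_2^2+\eta\big)+K\epsilon^2 .\tag{2.11}$$

By Chernoff's bound, a fixed deviation of $\mu_N(f)$ from $n(f)$ has a probability exponentially small in $N\beta$. Adding $W_N$ multiplies probabilities by at most $e^{2N\beta\|W_N\|_\infty}=e^{o(N\beta)}$. Therefore, in the trap $V_N$,

$$\mu_N\to n\quad\text{weakly, in probability.}\tag{2.12}$$

### D. Force and current fluctuations

For a vector field $u\in C_c^\infty$, define the force field

$$F(u)=\sqrt{\beta/N}\sum_i\big[\beta^{-1}\mathrm{div}\,u(x_i)-u(x_i)\cdot\nabla_iU\big].\tag{2.13}$$

It is square integrable by (2.6). Its gradient is $\nabla_iF(u)=-\sqrt{\beta/N}\,w_i$, where

$$w_i=\nabla\big(u\cdot\nabla V_N-\beta^{-1}\mathrm{div}\,u\big)(x_i)+\frac1N\sum_{j\ne i}\kappa(x_i,x_j),$$

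$$\kappa(x,y)=\nabla_x\big[(u(x)-u(y))\cdot\nabla g(x-y)\big].$$

The difference $u(x)-u(y)$ makes this kernel locally integrable: $|\kappa|\le K|x-y|^{1-d}$. The macroscopic counterpart of $w_i$ is the bounded continuous field

$$w=\nabla(u\cdot\nabla V)+\int\kappa(\cdot,y)n(y)\,dy=\nabla(u\cdot\nabla\zeta)+P(nu).$$

Since $\zeta=0$ in $\Sigma$, we have $w=Su$ there.

Split $\kappa$ with a smooth cutoff at the distance $\delta$. By (2.6), the near part contributes at most $K\delta$ to $\|w_1-w(x_1)\|$ once $\lambda\le\delta$. The far part is bounded and Lipschitz in $y$, uniformly in $x$, so its contribution tends to zero by (2.12). Letting $\delta\to0$ gives the key estimate

$$\|w_1-w(x_1)\|\to0 .\tag{2.14}$$

Next, integration by parts gives

$$\langle F(u)\,G\rangle=-(N\beta)^{-1/2}\Big\langle\sum_iu(x_i)\cdot\nabla_iG\Big\rangle\tag{2.15}$$

for $G=\rho(f)$, $F(u)$ or $e^{ikF(u)}$. Collisions produce no boundary term. To see this, insert a cutoff on the pair distances. Its derivative along $\sum u(x_i)\cdot\nabla_i$ is bounded, because $u$ is Lipschitz, and tends to zero pointwise as the cutoff is removed.

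By (2.12) and (2.14), $Q=N^{-1}\sum u(x_i)\cdot w_i$ converges in mean to $\int nu\cdot Su=\|Su\|_2^2$. Equation (2.15) gives

$$\langle F(u)^2\rangle=\langle Q\rangle,\qquad \frac d{dk}\langle e^{ikF(u)}\rangle=-k\langle Qe^{ikF(u)}\rangle .$$

Hence $F(u)$ becomes Gaussian, with variance $\|Su\|_2^2$. Given the positions, $J(u)$ is exactly Gaussian, centered, with variance $\mu_N(|u|^2)$.

For a pair $z=(u,u')$ of $C_c^\infty$ fields, put

$$X(z)=J(u)+F(u'),\qquad \hat z=(u,Su').$$

The vectors $\hat z$ are dense in $\mathcal H$. We have shown that $\|X(z)\|\to\|\hat z\|_{\mathcal H}$, and that $X(z)$ tends in law to a centered Gaussian of variance $\|\hat z\|^2_{\mathcal H}$.

For a sequence of observables $Y$ and a vector $\psi\in\mathcal H$, write

$$Y\sim\psi\quad\text{if}\quad\|Y-X(z)\|\to\|\psi-\hat z\|_{\mathcal H}\ \text{ for every }z .\tag{2.16}$$

By the triangle inequality, it is enough that $\|\psi-\hat z\|_{\mathcal H}$ and $\limsup\|Y-X(z)\|$ can be made arbitrarily small together. The relation is therefore linear. Any finite family $Y_k\sim\psi_k$ becomes jointly Gaussian, and its covariances tend to the scalar products $\langle\psi_k|\psi_l\rangle$. In particular, $J(u)\sim(u,0)$ for every bounded continuous $u$.

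### E. Charge fluctuations

We have $\langle J(u)\rho(f)\rangle=0$. By (2.15) and (2.12),

$$\langle F(u')\rho(f)\rangle\to-\int nu'\cdot\nabla f=-\int Su'\cdot e_f .$$

Expanding the square gives

$$\|\rho(f)-X(z)\|^2=C^N_{ff}(0)-\|e_f\|_2^2+\|\psi_f-\hat z\|_{\mathcal H}^2+o(1).\tag{2.17}$$

Since the $\hat z$ are dense, in every trap

$$\liminf C^N_{ff}(0)\ge\|e_f\|_2^2 .\tag{2.18}$$

Moreover, $\rho(f)\sim\psi_f$ if and only if

$$C^N_{ff}(0)\to\|e_f\|_2^2 .\tag{2.19}$$

We now show that (2.19) is generic. Choose $\tau_N\to0$ with $\epsilon/\tau_N\to0$. Fix test functions $h$ and $f$, and let $\gamma_N(\xi)$ be the value of $C^N_{ff}(0)$ in the trap $V-\tau_N(h+\xi f)$. Put $G_N(h)=\tau_N^{-2}\Lambda_N(\tau_Nh)$. Then $\gamma_N(\xi)=\partial_\xi^2G_N(h+\xi f)$, so that for any $L>0$

$$G_N(h+Lf)+G_N(h-Lf)-2G_N(h)=\int_{-L}^L(L-|\xi|)\,\gamma_N(\xi)\,d\xi .\tag{2.20}$$

First take $h=0$ and $L=1$. Fatou's lemma and (2.18) give $\liminf[G_N(f)+G_N(-f)]\ge\|e_f\|_2^2$. On the other hand, (2.11) gives $\limsup G_N(\pm f)\le\|e_f\|_2^2/2$. Hence $G_N(f)\to\|e_f\|_2^2/2$ for every test function.

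For general $h$, the left side of (2.20) thus tends to $L^2\|e_f\|_2^2$. In other words, the weighted integral of $\gamma_N-\|e_f\|_2^2$ tends to zero. So does that of its negative part, by (2.18) and dominated convergence. As $L$ is arbitrary,

$$\int_{-L}^L\big|\gamma_N(\xi)-\|e_f\|_2^2\big|\,d\xi\to0\qquad\text{for all }L .\tag{2.21}$$

A single imperfection can serve for all observables. Take test functions $f_k$ with $\sum\|f_k\|_{C^2}<\infty$, independent standard Gaussian variables $\xi_k$, and

$$V_N=V-\tau_NW,\qquad W=\sum_k\xi_kf_k .\tag{2.22}$$

Let $\mathcal T$ be the set of sums $\sum c_kf_k$ with $\sum c_k^2<\infty$. For $f\in\mathcal T$ we can write $W=h+\xi f$, where $\xi=\sum c_k\xi_k/\sum c_k^2$ is Gaussian and independent of $h$. Conditionally on $h$, (2.21) shows that (2.19) holds in probability.

The set $\mathcal T$ can be made to contain all of $C_c^\infty$. Take a smooth cutoff $\chi$, equal to 1 for $|x|\le1$ and to 0 for $|x|\ge2$, and use the real and imaginary parts of

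$$2^{-R}(1+|p|)^{-d-3}\chi(x/R)\,e^{ip\cdot x/R},\qquad R=1,2,\dots,\quad p\in\mathbb Z^d .$$

Any countable family of further test functions can be added after rescaling. We have proved:

**Theorem 1.** *In the limit (2.2), the lower bound (2.18) holds in every trap. Whenever (2.19) holds, $\rho(f)$ converges in law to a centered Gaussian of variance $\|e_f\|_2^2$. In the trap (2.22), with any $\epsilon\ll\tau_N\ll1$, both convergences hold for every $f\in\mathcal T$, in probability with respect to $W$.*

Thermal averages are taken at fixed $W$, so the imperfection is not itself a source of fluctuations. For $d=3$ and $\beta=\Gamma N^{2/3}$, any $N^{-1/3}\ll\tau_N\ll1$ is allowed, and

$$\mathrm{Var}\sum_if(x_i)=\Gamma^{-1}N^{1/3}\big(\|e_f\|_2^2+o(1)\big).\tag{2.23}$$

This holds for every $\Gamma>0$, and $f$ may overlap the boundary of the plasma.

Under (2.2) alone, the imperfection cannot be omitted. Take an isotropic harmonic trap and $f(x)=e^{-|x-y|^2}$ with $y\ne0$. For $N\ge2$ distinct points, $\sum f(x_i)$ is never invariant under rotations of the configuration. Indeed, let $x_1$ have maximal norm, and move $y$ by an angle $\vartheta$ along a great circle starting in the direction of $x_1$. The sum is an entire function of $\vartheta$. As $\vartheta\to i\infty$ the term $i=1$ dominates and diverges, so the sum is not constant.

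At fixed $N$ and large $\beta$, the Gibbs measure is rotation invariant and concentrates near the compact set of ground states. Therefore $C^N_{ff}(0)\ge c_N\beta$ with $c_N>0$. If $\beta_N$ grows fast enough, $C^N_{ff}(0)\to\infty$: the free orientation of the crystal violates the macroscopic static formula.

## III. COLLECTIVE MODES AND CORRELATIONS

### A. Plasma of any shape in a magnetic field

The linearized cold-fluid equations are

$$\partial_t(v,E)=A(v,E):=\big(Bv+E|_\Sigma,\,-Sv\big).\tag{3.1}$$

The operator $A$ is bounded and skew-adjoint on $\mathcal H$, and its spectral resolution is the set of collective modes. Equipartition among these modes predicts the correlation

$$C_{fh}(t)=\langle\psi_f|e^{tA}\psi_h\rangle .\tag{3.2}$$

To derive it, let $\mathcal L$ be the time derivative along (2.1). Direct differentiation gives

$$\mathcal LJ(u)=F(u)-J(Bu)+\sqrt{\beta/N}\sum_i\big[v_i\cdot(v_i\cdot\nabla)u(x_i)-\beta^{-1}\mathrm{div}\,u(x_i)\big],\tag{3.3}$$

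$$\mathcal LF(u)=-\sqrt{\beta/N}\sum_iv_i\cdot w_i .\tag{3.4}$$

Given the positions, the terms of the last sum in (3.3) are independent and centered. Its contribution has norm at most $K\beta^{-1/2}$. Averaging over the velocities in (3.4),

$$\|\mathcal LF(u)+J(w)\|=\|w_1-w(x_1)\|,$$

which tends to zero by (2.14). Since $w=Su$ in $\Sigma$, the equations close:

$$\mathcal LX(z)\sim-A\hat z .\tag{3.5}$$

Fix $t$, $z$ and $\eta>0$. Truncate the series for $e^{-sA}\hat z$ and approximate its nonconstant coefficients. This gives a polynomial path $z(s)$ of pairs of $C_c^\infty$ fields, with $z(0)=z$, such that for $|s|\le|t|$

$$\|\hat z(s)-e^{-sA}\hat z\|_{\mathcal H}\le\eta,\qquad\|\partial_s\hat z(s)+A\hat z(s)\|_{\mathcal H}\le\eta .$$

Along every trajectory,

$$X_t(z)-X_0(z(t))=\int_0^t\big[\mathcal LX(z(s))-X(\partial_sz(s))\big]_{t-s}\,ds .$$

The Gibbs measure is invariant, so the time shift does not affect the norm of the integrand. By (3.5) this norm is bounded uniformly in $s$ and $N$, and its limit is at most $\eta$. Hence $X_t(z)\sim e^{-tA}\hat z$. Both evolutions are isometries, so by density

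$$Y\sim\psi\quad\Longrightarrow\quad Y_t\sim e^{-tA}\psi .\tag{3.6}$$

Charge conservation reads $\mathcal L\rho(f)=J(\nabla f)$, and $(\nabla f,0)=-A\psi_f$. We integrate (3.6) in time, applying dominated convergence to the covariances in (2.16). This gives

$$\rho_t(f)-\rho_0(f)\sim(e^{-tA}-1)\psi_f .\tag{3.7}$$

Furthermore, $\dot C^N_{fh}(0)=0=\dot C_{fh}(0)$, and by (3.6)

$$\ddot C^N_{fh}(t)=-\langle J_t(\nabla f)J_0(\nabla h)\rangle\to\ddot C_{fh}(t),$$

with a uniform bound. This can be integrated twice. Finally, $\|\rho_t(f)-\rho_{t'}(f)\|\le\|\nabla f\|_\infty|t-t'|$, so the increments are tight as continuous processes by Kolmogorov's criterion. We have proved:

**Theorem 2.** *In the limit (2.2), for every trap of Section II-A and every $B$,*

$$C^N_{fh}(t)-C^N_{fh}(0)\to C_{fh}(t)-C_{fh}(0),\tag{3.8}$$

*uniformly on bounded time intervals. The currents and the charge increments become jointly Gaussian, with the covariances given by (3.6) and (3.7).*

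*If $f$ and $h$ satisfy (2.19), then*

$$C^N_{fh}(t)\to C_{fh}(t),\tag{3.9}$$

*and $\rho_t(f),\rho_t(h)$ converge in law to stationary Gaussian processes with the covariances (3.2). In the trap (2.22) this holds for all $f,h\in\mathcal T$, in probability with respect to $W$.*

The last statement follows from Theorem 1 by extracting almost surely convergent subsequences.

For $d=2$, a harmonic isotropic trap, fixed $\beta/N$ and $f\in C_c^\infty$, Ref. [8] proves that the Laplace transform of $\rho(f)$ converges to that of the Gaussian of variance $\|e_f\|_2^2$. This implies (2.19). For the magnetized disk of Ref. [3], (3.9) therefore needs no imperfection.

To evaluate (3.2), take the Laplace transform of (3.1) with initial data $(0,e_h)$, for $s>0$. Eliminate $v$ and write $s\hat E=\nabla\Psi$. Then

$$\mathrm{div}(\varepsilon\nabla\Psi)=\mathrm{div}\,e_h,\qquad\varepsilon=1+\frac ns(s-B)^{-1},\qquad s\hat C_{fh}(s)=\int e_f\cdot\nabla\Psi .\tag{3.10}$$

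The symmetric part of $\varepsilon$ is at least 1, so this dielectric problem has a unique solution of finite energy.

### B. Spheroidal plasma in a magnetic field

Let $d=3$ and $n=1$. Let $\Sigma$ be a spheroid with semi-axes $a,a,b$, and let $Bv=\Omega\,v\wedge\hat{\mathbf z}$. Inside the plasma,

$$\varepsilon=\mathrm{diag}(\varepsilon_1,\varepsilon_1,\varepsilon_3)+\frac B{s(s^2+\Omega^2)},\qquad\varepsilon_1=1+\frac1{s^2+\Omega^2},\quad\varepsilon_3=1+\frac1{s^2}.$$

We use the spheroidal coordinates of Ref. [3]:

$$x+iy=[(\xi^2-c^2)(1-\eta^2)]^{1/2}e^{i\varphi},\qquad z=\xi\eta,\qquad c^2=b^2-a^2 .$$

The surface is $\xi=b$. The spherical harmonics $Y_{lm}(\eta,\varphi)$ are orthonormal for $do=d\eta\,d\varphi$. Put

$$k=\frac bc,\qquad k_s^2=\frac{b^2}{b^2-a^2\varepsilon_3/\varepsilon_1},\qquad R_{lm}(k)=\frac{kP_l^{m\prime}(k)}{P_l^m(k)},\qquad q_{lm}=-\frac{a^2}b\,\frac{kQ_l^{m\prime}(k)}{Q_l^m(k)}.$$

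Here $Q_l^m$ is the Legendre function which decays at infinity, and $R_{lm}$ is a rational function of $k^2$.

Let $\Psi^s_{lm}$ equal $Y_{lm}$ on the surface and solve $\mathrm{div}(\varepsilon\nabla\Psi)=0$ on each side. Outside it does not depend on $s$ and equals

$$\Psi_{lm}=\frac{Q_l^m(\xi/c)}{Q_l^m(k)}\,Y_{lm}.$$

Inside, as in Dubin's solution [4], the change of variable $z=(\varepsilon_3/\varepsilon_1)^{1/2}z'$ gives Laplace's equation in a spheroid with parameter $k_s$. The solution there is proportional to $P_l^m(\xi'/c')Y_{lm}(\eta',\varphi)$, with $\eta'=\eta$ on the surface.

The vector area element is

$$a^2b\,(x/a^2,\,y/a^2,\,z/b^2)\,do=a^2\,\partial_\xi\mathbf r\,do .$$

The symmetric part of $\varepsilon$ then gives the inner flux $\varepsilon_3(a^2/b)R_{lm}(k_s)Y_{lm}\,do$. The antisymmetric part gives $b\Omega\,\partial_\varphi Y_{lm}\,do/[s(s^2+\Omega^2)]$. The outer flux is $-q_{lm}Y_{lm}\,do$. The inner minus the outer flux is therefore $D_{lm}(s)Y_{lm}\,do$, with

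$$D_{lm}(s)=\frac{a^2}b\,\varepsilon_3R_{lm}(k_s)+\frac{imb\Omega}{s(s^2+\Omega^2)}+q_{lm}.\tag{3.11}$$

The equation $D_{lm}(-i\omega)=0$ is the dispersion relation of Ref. [4].

Consider the form $\int\nabla\bar\phi\cdot\varepsilon\nabla\Psi$. By Green's formula it is diagonal on the $\Psi^s_{lm}$, with entries $D_{lm}(s)$. It does not couple them to functions which vanish on the surface. Since the $Y_{lm}$ are complete, these two families span the space of finite energy. Also, $e_h$ is orthogonal to every gradient which vanishes in $\Sigma$, which removes the exterior functions and the term $l=0$. The solution of (3.10) gives

$$s\hat C_{fh}(s)=\iint_{\Sigma\times\Sigma}\Delta f\;G_s\;\Delta h+\sum_{l\ge1}\sum_{|m|\le l}\frac{\big(\int e_f\cdot\nabla\Psi^s_{lm}\big)\big(\int e_h\cdot\nabla\overline{\Psi^s_{lm}}\big)}{D_{lm}(s)},\tag{3.12}$$

where $G_s$ is the Dirichlet Green function of $-\varepsilon_1(\partial_x^2+\partial_y^2)-\varepsilon_3\partial_z^2$ in $\Sigma$.

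The electric potential at an exterior point $\mathbf r$ is obtained by taking for $f$ the potential of a small smooth spherical unit charge centered there. Then $\Delta f=0$ in $\Sigma$, so the first term of (3.12) vanishes. Moreover, $\Psi^s_{lm}$ may be replaced by $\Psi^\infty_{lm}$, which is harmonic inside and has its gradient in $\mathcal G$. Thus

$$\int e_f\cdot\nabla\Psi^s_{lm}=\int\nabla f\cdot\nabla\Psi^\infty_{lm}=\Psi_{lm}(\mathbf r).$$

In Gaussian units, with $t$ and $\Omega$ still scaled by $\omega_p$, the limiting truncated correlation outside the plasma is

$$\langle\Phi(\mathbf r,t)\Phi(\mathbf r',0)\rangle^{\rm T}=4\pi k_BT\sum_{l\ge1}\sum_{|m|\le l}\Psi_{lm}(\mathbf r)\overline{\Psi_{lm}(\mathbf r')}\ \sum_{\rm poles}\mathrm{Res}\,\frac{e^{st}}{sD_{lm}(s)} .\tag{3.13}$$

The function $1/(sD_{lm})$ is rational. By (3.12), it is a positive multiple of a diagonal matrix element of $(s-A)^{-1}$. Its poles are therefore simple and imaginary, and their residues, which are the thermal weights of the modes, are positive.

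The residues add up to $1/D_{lm}(\infty)$, which does not depend on $\Omega$. The Wronskian of the Legendre functions gives, for $m\ge0$,

$$\frac1{D_{lm}(\infty)}=\frac{(-1)^m}c\,\frac{(l-m)!}{(l+m)!}\,P_l^m(k)Q_l^m(k).$$

At $t=0$, (3.13) thus reduces to the static result, Eq. (2.8) of Ref. [3]. For an unmagnetized sphere, $D_{lm}=b(2l+1+l/s^2)$, and we recover the surface frequencies $\omega^2=l/(2l+1)$.

For $\Omega\ne0$, the oscillating modes do not exhaust the static correlation. As $s\to0$, we have $k_s\to0$ and $\varepsilon_3k_s^2\to-(1+\Omega^{-2})b^2/a^2$. If $l-m$ is odd, $D_{lm}$ diverges like $s^{-2}$. If $l-m$ is even and $m\neq0$, it diverges like $s^{-1}$. For $m=0$ and $l$ even, however, $R_{l0}(k_s)\simeq-l(l+1)k_s^2$, and $D_{l0}(0)$ is finite. The time average of (3.13) is then

$$4\pi k_BT\sum_{l=2,4,\dots}\frac{\Psi_{l0}(\mathbf r)\Psi_{l0}(\mathbf r')}{q_{l0}+l(l+1)\,b\,(1+\Omega^{-2})}.\tag{3.14}$$

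This part is carried by stationary drifts, $E+Bv=0$. For the axial quadrupole of a sphere it is a fraction $5/(9+6\Omega^{-2})$ of the variance, which exceeds one half in a strong field.

## CONCLUSION

For smooth macroscopic observables and bounded times, the collective-mode description follows from the microscopic dynamics, at any coupling and in any phase. The only possible departure from it is an additional time-independent variance, which is absent for a generic small imperfection of the trap.

We have not shown that the imperfection can be removed in three dimensions at *fixed* coupling, since the counterexample of Section II-E requires a diverging coupling. The damping of the modes, and the slow relaxation of the plateau (3.14), take place on longer times than those controlled here.

## REFERENCES

[1] Ph. A. Martin, Rev. Mod. Phys. **60**, 1075 (1988).

[2] B. Jancovici, J. Stat. Phys. **80**, 445 (1995).

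[3] G. Téllez, *Collective modes and correlations in one-component plasmas*, LPTHE Orsay 96-39 (1996); Phys. Rev. E **55**, 3400 (1997).

[4] D. H. E. Dubin, Phys. Rev. Lett. **66**, 2076 (1991).

[5] D. H. E. Dubin and J. P. Schiffer, Phys. Rev. E **53**, 5249 (1996).

[6] F. Anderegg, N. Shiga, J. R. Danielson, D. H. E. Dubin, C. F. Driscoll, and R. W. Gould, Phys. Rev. Lett. **90**, 115001 (2003).

[7] B. Jancovici, J. L. Lebowitz, and Ph. A. Martin, J. Stat. Phys. **41**, 941 (1985).

[8] T. Leblé and S. Serfaty, Geom. Funct. Anal. **28**, 443 (2018); arXiv:1609.08088.

[9] R. Bauerschmidt, P. Bourgade, M. Nikula, and H.-T. Yau, Adv. Theor. Math. Phys. **23**, 841 (2019); arXiv:1609.08582.

[10] S. Serfaty, Ann. Inst. H. Poincaré Probab. Statist. **59**, 1074 (2023); *Lectures on Coulomb and Riesz gases*, arXiv:2407.21194.

[11] A. Cohen and F. Hernández, arXiv:2510.27129.

[12] M. Duerinckx and P.-E. Jabin, arXiv:2605.28979, arXiv:2608.04104 and arXiv:2612.40996, and references therein.

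[13] S. Serfaty, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. **169**, 2887 (2020).

[14] E. Thoma, arXiv:2210.05902 and arXiv:2501.02733.

[15] G. Lambert, M. Ledoux, and C. Webb, Ann. Probab. **47**, 2619 (2019).

[16] N. D. Mermin, Phys. Rev. **176**, 250 (1968).

[17] S. Ghirlanda and F. Guerra, J. Phys. A **31**, 9149 (1998).

[18] K. I. Golden and G. J. Kalman, Phys. Plasmas **7**, 14 (2000).
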